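\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Codimension one PSC foliations]{Codimension one foliations with positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

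\begin{abstract}
We prove that a closed manifold admits a metric of positive scalar curvature if it carries a codimension one foliation whose leaves have positive scalar curvature. No spin assumption is made, and the dimension and fundamental group are arbitrary. This answers a question recorded by Zhang for all foliations of codimension one, and for all foliations of manifolds of dimension at most four. In particular, the Seiberg--Witten invariants obstruct such foliations.

We also answer the question for transversely conformal foliations of any codimension. The general case of higher codimension is not resolved.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this article is the passage from the \emph{scalar curvature} of the leaves of a foliation to that of the ambient manifold. Let $\cF$ be a smooth foliation of a closed manifold $M$. We call $\cF$ a \emph{PSC foliation} if the bundle $T\cF$ has a smooth metric $g$ whose restriction to every leaf has positive scalar curvature (PSC), $R_g>0$.

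If the leaves are the fibers of a bundle, then $M$ itself has a PSC metric, obtained by enlarging the base. A general foliation has no base. Its leaves can be non-compact and dense, and nearby leaves can diverge exponentially. This divergence contributes negative curvature, which does not go away when the transverse directions are enlarged. The following is described by Zhang \cite{Zhang17} as a longstanding open question.

\begin{question}\label{q:zhang}
Does a closed manifold with a PSC foliation admit a PSC metric?
\end{question}

Most of the evidence comes from index theory. Connes \cite{Connes} proved that $\hat A(M)=0$ when $M$ is oriented and $T\cF$ is spin. Zhang \cite{Zhang17} proved that the $\alpha$-invariant vanishes when $M$ is spin. By \cite{GL80,Stolz}, this answers Question \ref{q:zhang} for simply connected manifolds of dimension at least five. Enlargeability obstructions were obtained under spin hypotheses in \cite{Zhang17,BH,Zhang20}. For foliations of codimension one, an approach to the question was outlined by Gromov \cite[p.~193]{Gromov96}; see also \cite[\S 6.5]{Gromov23}. We resolve this case.

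\begin{theorem}\label{thm:codim1}
Suppose that a closed manifold $M$ has a PSC foliation of codimension one. Then $M$ admits a metric of positive scalar curvature.
\end{theorem}

(Neither $M$ nor the foliation needs to be orientable.) Thus every obstruction to PSC metrics on closed manifolds, including the recent non-spin ones announced in \cite{BiZhu,OpenAI}, also obstructs PSC foliations of codimension one. In low dimensions we obtain a complete answer.

\begin{theorem}\label{thm:dim4}
Suppose that $M$ is a closed manifold of dimension at most four with a PSC foliation of any codimension. Then $M$ admits a metric of positive scalar curvature.
\end{theorem}

This makes gauge theory available as an obstruction.

\begin{corollary}\label{cor:SW}
A closed oriented $4$-manifold with $b^+\geq 2$ and a non-zero Seiberg--Witten invariant has no PSC foliation. The manifold
\[
K3\,\#\,2\overline{\CP}{}^2\,\#\,13(S^1\times S^3)
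\]
has no PSC foliation either, although it has foliations of codimension one and is homeomorphic to a PSC manifold.
\end{corollary}

These results come from an inequality that holds in every codimension. The normal bundle $N=TM/T\cF$ carries the Bott connection, which is defined and flat along the leaves. We call an object \emph{parallel} if this connection preserves it. A conformal structure on $N$, or on a quotient of parallel subbundles, has a \emph{shear} $\mathring B$, which vanishes exactly when the structure is parallel (Definition \ref{def:distortion}).

\begin{theorem}\label{thm:main}
Let $\cF$ be a foliation of a closed Riemannian manifold $(M,G_0)$, and let $g=G_0|_{T\cF}$. Let $0=N_0\subset N_1\subset\dots\subset N_m=N$ be smooth parallel subbundles. Give each $N_j/N_{j-1}$ a smooth conformal structure, with shear $\mathring B_j$. Then for every $\eps>0$ there are a smooth metric $G\geq G_0$ and a smooth vector field $Z$ on $M$ such that
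\begin{equation}\label{eq:main}
R_G+2\Div_G Z-|Z|_G^2\ \geq\ R_g-\sum_{j=1}^m|\mathring B_j|_g^2-\eps .
\end{equation}
If $\dim M\geq3$ and $R_g>\sum_j|\mathring B_j|^2_g$ everywhere, then $M$ admits a PSC metric.
\end{theorem}

In particular, Question \ref{q:zhang} has a positive answer for transversely conformal foliations, and whenever $N$ has a complete flag of parallel subbundles. For arbitrary foliations of codimension two we deduce the following.

\begin{theorem}\label{thm:codim2}
Suppose that a closed manifold $M$ has a PSC foliation of codimension two. Then the total space of the circle bundle of $N$ admits a PSC metric. If moreover $N$ is trivial and $M$ is orientable of dimension five or six, then $M$ admits a PSC metric.
\end{theorem}

\subsection{On higher codimension}
We do not settle Question \ref{q:zhang} in general. Our method removes the part of the transverse distortion that is described by real-valued closed $1$-forms, one form at a time. The shear is matrix-valued, and it remains as an error term in \eqref{eq:main}. The first case left open is that of three-dimensional leaves in a $5$-manifold.

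\subsection{Outline of techniques}
Our method resembles the way Chodosh--Maximo--Mukherjee \cite{CMM} use Gromov's $\mu$-bubbles \cite{Gromov23}. A non-compact manifold of uniformly positive scalar curvature need not contain a useful minimal hypersurface. However, a slowly varying prescribed mean curvature holds a hypersurface in place, and this hypersurface inherits positive scalar curvature. In \cite{CMM} this reduces a question about open $4$-manifolds to compact objects that gauge theory can obstruct.

We work in $\tilde L\times\R$, where $\tilde L$ is the universal cover of a leaf. In codimension one, the divergence of nearby leaves is measured by a closed $1$-form, with a primitive $u$ on $\tilde L$. We find a $\mu$-bubble at bounded distance from the graph of $Tu$, where $T$ is large. The bubble is again a graph, so it is smooth in every dimension and defines a new metric on the \emph{same} leaf. This metric has positive scalar curvature in a weighted sense. After a change of transverse metric, nearby leaves diverge at rate at most $1/T$. The maximum principle shows that the bubbles vary continuously from leaf to leaf. We can then enlarge the transverse directions as for a bundle.

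It is essential here that the topology never changes. A PSC hypersurface separating $M\times\R$ would not be enough when $\dim M=4$; see \cite[Remark 1.25]{Rosenberg}.

Several tools are borrowed. The zeroth order term in our equation and the curvature identity on the graph are modeled on Schoen--Yau's treatment of Jang's equation \cite{SY81}. The weighted scalar curvature is that of Perelman \cite{Perelman}. Enlarging the steps of a triangular normal bundle at different rates is due to Connes \cite{Connes}.

\subsection{Organization}
Section \ref{sec:overview} collects the leafwise geometry that we need. The $\mu$-bubbles are constructed in Section \ref{sec:bubble}. Theorems \ref{thm:main} and \ref{thm:codim1} are proved in Section \ref{sec:construct}, and the remaining results in Section \ref{sec:low}. Appendix \ref{app:adiabatic} contains a curvature computation.

\section{Overview of leafwise geometry}\label{sec:overview}

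Throughout, $\cF$ has dimension $p$ and codimension $q$. Foliated charts have coordinates $(x,y)\in\R^p\times\R^q$, and their plaques are the sets where $y$ is constant. Unless a metric on $M$ is indicated, the operators $d$, $\nabla$, $\Div$ and $\Delta$ act along the leaves.

A function or tensor on $M$ is \emph{leafwise smooth} if its components have $x$-derivatives of all orders, all continuous in $(x,y)$. By mollifying in charts and using a partition of unity, we can approximate such a tensor by smooth ones, uniformly together with its $x$-derivatives of order at most two.

Fix a finite atlas of relatively compact foliated charts. We define H\"older norms on a leaf by taking the supremum over its plaques. Since $M$ is compact, a leafwise smooth metric makes every leaf complete with bounded curvature. Omori's maximum principle \cite{Omori} therefore applies: if $\phi$ is a bounded $C^2$ function on a leaf, there is a sequence of points along which
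\begin{equation}\label{eq:omori}
\phi\to\sup\phi,\qquad |d\phi|\to0,\qquad \nabla^2\phi\leq o(1)\,g .
\end{equation}

For a metric $g$ and a function $f$ we write
\[
P(g,f)=R_g+2\Delta f-|\nabla f|^2,\qquad \Ric_f=\Ric+\nabla^2f,\qquad \Div_fX=\Div X-X(f).
\]

The Bott connection on $N$ is characterized by the condition that the classes of the fields $\partial_{y^a}$ are parallel in each foliated chart. It induces a flat leafwise connection on every quotient $Q$ of parallel subbundles.

\begin{definition}\label{def:distortion}
The \emph{distortion} of a metric $k$ on $Q$ is the leafwise $1$-form $B_k$, with values in the $k$-symmetric endomorphisms of $Q$, given by
\[
k(B_k(X)\,\cdot\,,\cdot)=\tfrac12\nabla_Xk .
\]
Its trace is denoted by $\tau_k$, and its trace-free part $\mathring B_k$ is the \emph{shear}.
\end{definition}

In a parallel frame $\tau_k=\frac12d\log\det k$, so $\tau_k$ is closed along the leaves. Moreover
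\begin{equation}\label{eq:conformal-B}
B_{e^{2w}k}=B_k+dw\otimes\mathrm{Id}.
\end{equation}
Hence the shear and its Hilbert--Schmidt norm depend only on the conformal class of $k$. The shear is zero if $Q$ has rank one.

The next proposition measures the cost of the distortion. It is a form of the standard adiabatic limit formula, and we prove it in Appendix \ref{app:adiabatic}.

\begin{proposition}\label{prop:adiabatic}
Let $g$ and $k$ be smooth metrics on $T\cF$ and $N$, and let $f\in C^\infty(M)$. Identify $N$ with a complement of $T\cF$ in $TM$. Set $G_\lambda=g\oplus\lambda^2k$, and let $Z$ be the leafwise vector field $g$-dual to $df+\tau_k$. Then
\[
R_{G_\lambda}+2\Div_{G_\lambda}Z-|Z|^2_{G_\lambda}\ \longrightarrow\ P(g,f)-|B_k|_g^2
\]
uniformly on $M$ as $\lambda\to\infty$.
\end{proposition}

A conformal change removes the vector field, as in \cite{SY81}.

\begin{lemma}\label{lem:conformal}
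Let $(M^n,G)$ be closed, with $n\geq3$. If $S:=R_G+2\Div_GZ-|Z|_G^2$ is positive for some vector field $Z$, then $G$ is conformal to a PSC metric.
\end{lemma}

\begin{proof}
We may assume that $M$ is connected. For $\psi\not\equiv0$, integration by parts gives
\[
\int_M4|\nabla^G\psi|^2+R_G\psi^2=\int_M|2\nabla^G\psi+\psi Z|^2+S\psi^2>0 .
\]
Since $\frac{4(n-1)}{n-2}>4$, the conformal Laplacian $-\frac{4(n-1)}{n-2}\Delta_G+R_G$ has positive first eigenvalue. If $\psi>0$ is a first eigenfunction, then $\psi^{4/(n-2)}G$ has positive scalar curvature.
\end{proof}

\section{Stretching the leaves via \texorpdfstring{$\mu$}{mu}-bubbles}\label{sec:bubble}

The following proposition is the main step. It says that any leafwise cohomology class of degree one can be made arbitrarily small, with arbitrarily little loss of weighted scalar curvature. We first draw a consequence and then give the proof.

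\begin{proposition}\label{prop:stretch}
Let $g$ be a metric on $T\cF$, let $f$ be a function, and let $\alpha$ be a leafwise closed $1$-form, all leafwise smooth. For every $\eps>0$ there are a leafwise smooth metric $g'$ and leafwise smooth functions $f'$ and $w$ such that
\[
g'\geq g,\qquad |\alpha+dw|_{g'}\leq\eps,\qquad P(g',f')\geq P(g,f)-\eps .
\]
\end{proposition}

\begin{corollary}\label{cor:stretch}
Let $g$ be a smooth metric on $T\cF$ and let $\alpha_1,\dots,\alpha_m$ be smooth leafwise closed $1$-forms. For every $\eps>0$ there are a smooth metric $g'$ on $T\cF$ and functions $f',w_1,\dots,w_m\in C^\infty(M)$ such that
\[
g'>g,\qquad |\alpha_j+dw_j|_{g'}<\eps\ \text{ for all }j,\qquad P(g',f')>R_g-\eps .
\]
\end{corollary}

\begin{proof}
Choose $\delta>0$ so small that $g_0=(1+\delta)g$ satisfies $R_{g_0}>R_g-\eps/2$, and put $f_0=0$. For $j=1,\dots,m$, apply Proposition \ref{prop:stretch} to $(g_{j-1},f_{j-1},\alpha_j)$ with tolerance $\eps/(2m)$, and call the result $(g_j,f_j,w_j)$.

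Increasing a metric decreases the norm of a $1$-form. Hence $g_m$, $f_m$ and the $w_j$ satisfy the three strict inequalities. These involve only leafwise derivatives of order at most two, and $M$ is compact. They therefore persist under smooth approximation.
\end{proof}

\subsection{Graphical \texorpdfstring{$\mu$}{mu}-bubbles and the proof of Proposition \ref{prop:stretch}}

We begin with a local identity, which plays the role of the second variation formula.

\begin{lemma}\label{lem:graph}
Let $f$ and $v$ be smooth functions on a Riemannian manifold $(L,g)$. Set
\[
W=\sqrt{1+|\nabla v|^2},\qquad X=\frac{\nabla v}{W},\qquad h=\Div_fX,\qquad g'=g+dv\otimes dv .
\]
Let $\Sigma\cong(L,g')$ be the graph of $v$ in $(L\times\R,g+dz^2)$, with downward unit normal $\nu$ and second fundamental form $A$. Write $\Delta'_f=\Delta'-\langle\nabla'f,\nabla'\,\cdot\,\rangle$, where primes refer to $g'$. Then
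\begin{equation}\label{eq:jacobi}
W\Delta'_f(W^{-1})=-|A|^2-\Ric_f(\nu,\nu)-X(h),
\end{equation}
where $\Ric_f$ is computed on $L\times\R$, and
\begin{equation}\label{eq:graph}
P(g',f+\log W)=P(g,f)+h^2+2X(h)+|A|^2+|\nabla'\log W|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\nu=X-W^{-1}\partial_z$. The mean curvature of $\Sigma$ is $H=\Div X$, so its weighted mean curvature $H-\partial_\nu f$ equals $h$. Under a variation with normal velocity $\varphi\nu$, the weighted mean curvature has derivative
\[
-\Delta'_f\varphi-\big(|A|^2+\Ric_f(\nu,\nu)\big)\varphi .
\]
Translation along $-\partial_z$ preserves the weighted mean curvature. Its normal part is $W^{-1}\nu$, and its tangential part is $-\nabla'v=-W^{-1}X$ under the identification $\Sigma\cong L$. Therefore
\[
0=-\Delta'_f(W^{-1})-\big(|A|^2+\Ric_f(\nu,\nu)\big)W^{-1}-W^{-1}X(h),
\]
which is \eqref{eq:jacobi}.

Next, the Gauss equation and the formulas for the restriction of $f$ read
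\begin{gather*}
R_{g'}=R_g-2\Ric(\nu,\nu)+H^2-|A|^2,\\
\Delta'f=\Delta f-\nabla^2f(\nu,\nu)-H\partial_\nu f,\qquad |\nabla'f|^2=|\nabla f|^2-(\partial_\nu f)^2 .
\end{gather*}
Together they give
\[
P(g',f)=P(g,f)-2\Ric_f(\nu,\nu)+h^2-|A|^2 .
\]
Finally, the definition of $P$ gives
\begin{align*}
P(g',f+\log W)&=P(g',f)+2\Delta'_f\log W-|\nabla'\log W|^2\\
&=P(g',f)-2W\Delta'_f(W^{-1})+|\nabla'\log W|^2 .
\end{align*}
Substituting \eqref{eq:jacobi} cancels the term $\Ric_f(\nu,\nu)$ and yields \eqref{eq:graph}.
\end{proof}

The expression $h^2+2X(h)$ is the counterpart of the term $h^2+2\langle\nabla h,\nu\rangle$ in the stability inequality for $\mu$-bubbles; compare \cite[\S3]{CMM}.

Now let $g,f,\alpha$ be as in Proposition \ref{prop:stretch}, and fix constants $T,\eta>0$. For a function $w$ put
\begin{equation}\label{eq:notation}
\beta=\alpha+dw,\qquad W=\sqrt{1+T^2|\beta|^2},\qquad X=\frac{T\beta^\sharp}{W},
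\end{equation}
and consider the equation
\begin{equation}\label{eq:bubble}
\Div_fX=\eta w .
\end{equation}
On the universal cover $\tilde L$ of a leaf we can write $\alpha=du$. Then \eqref{eq:bubble} says that the graph of $T(u+w)$ in $\tilde L\times\R$ has prescribed weighted mean curvature $\eta(z/T-u)$. This is the $\mu$-bubble equation. In non-divergence form it is
\begin{equation}\label{eq:nondiv}
a^{ij}\big(\nabla_i\alpha_j+\nabla_i\nabla_jw\big)-X(f)=\eta w,\qquad a^{ij}=\frac TW\big(g^{ij}-X^iX^j\big).
\end{equation}
The eigenvalues of $(a^{ij})$ lie in $[T/W^3,T/W]$. Since $|X|\leq1$, we also have
\begin{equation}\label{eq:Xw}
X(w)=\beta(X)-\alpha(X)=\frac{W^2-1}{TW}-\alpha(X)\geq\frac{W-1}{T}-|\alpha| .
\end{equation}
This inequality will give both the gradient estimate and the curvature estimate.

\begin{lemma}\label{lem:existence}
On every leaf $L$, equation \eqref{eq:bubble} has a smooth solution $w$ with $\|w\|_{C^\ell(L)}\leq C_\ell$ for all $\ell$. The constants $C_\ell$ do not depend on $L$.
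\end{lemma}

\begin{proof}
Fix $\gamma\in(0,1)$. Replace $\alpha$ by $t\alpha$, and let $I$ be the set of $t\in[0,1]$ for which there is a solution of finite $C^{2,\gamma}(L)$ norm. We have $0\in I$, with $w=0$. By Schauder theory on the plaques, every such solution is smooth and each of its derivatives is bounded. We claim that these bounds can be chosen independently of $t$, $L$ and the solution.

Apply \eqref{eq:omori} to $w$ and to $-w$. By \eqref{eq:nondiv},
\[
\eta\sup_L|w|\leq pT\sup_M|\nabla\alpha|+\sup_M|\nabla f| .
\]

For the gradient estimate, let $v$ be a local primitive of $T\beta$. Lemma \ref{lem:graph} applies with $h=\eta w$, and the terms in \eqref{eq:jacobi} do not depend on the choice of primitive. Let $K=\sup_M|\Ric_f|$. By \eqref{eq:jacobi} and \eqref{eq:Xw},
\[
W\Delta'_f(W^{-1})\leq K+\eta\sup_M|\alpha|-\frac{\eta(W-1)}{T} .
\]
For the solution at hand, $W$ is bounded and $\Delta'_f$ is an elliptic operator with bounded coefficients and no zeroth order term. Apply \eqref{eq:omori} to $-W^{-1}$. Along the resulting sequence $W\to\sup W$, and the left side above has non-negative lower limit. Hence
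\[
\sup_LW\leq1+T\Big(\frac K\eta+\sup_M|\alpha|\Big).
\]

The equation is thus uniformly elliptic, with constants independent of $t$ and $L$. The interior H\"older estimate for the gradient \cite[Theorem 13.1]{GT} and the interior Schauder estimates now prove the claim. By the Arzel\`a--Ascoli theorem, $I$ is closed.

The linearization of the equation at a solution has the form
\[
\mathcal L=a^{ij}\nabla_i\nabla_j+b^i\nabla_i-\eta\colon\ C^{2,\gamma}(L)\to C^{0,\gamma}(L).
\]
It is uniformly elliptic and its coefficients lie in $C^{0,\gamma}(L)$. It is injective by \eqref{eq:omori}. If $L$ is compact, it is then surjective by the Fredholm alternative. Otherwise, given $\psi\in C^{0,\gamma}(L)$, solve $\mathcal L\phi=\psi$ with zero boundary values on an exhaustion of $L$ by smooth compact domains. The maximum principle gives $|\phi|\leq\eta^{-1}\sup|\psi|$, and the interior Schauder estimates yield a limit in $C^{2,\gamma}(L)$.

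So $\mathcal L$ is an isomorphism, and $I$ is open by the implicit function theorem. Therefore $1\in I$.
\end{proof}

Choose such a solution on every leaf. This defines a bounded function $w$ on $M$. The next lemma shows that the solutions fit together, whatever the holonomy of $\cF$ may be.

\begin{lemma}\label{lem:continuity}
The function $w$ is leafwise smooth on $M$.
\end{lemma}

\begin{proof}
Let $w^*$ and $w_*$ be the upper and lower semicontinuous envelopes of $w$ on $M$. The function $w^*-w_*$ is upper semicontinuous, so it attains its maximum $\delta\geq0$ at some point $o$. Choose sequences $o_i^\pm\to o$ with $w(o_i^+)\to w^*(o)$ and $w(o_i^-)\to w_*(o)$.

In a foliated chart around $o$, regard the restrictions of $w$ to the plaques through $o_i^\pm$ as functions of $x$. By Lemma \ref{lem:existence}, subsequences converge locally in $C^2$ to functions $w_\pm$ on the plaque through $o$. The coefficients of \eqref{eq:nondiv} are continuous in $y$, so $w_+$ and $w_-$ both solve the equation on this plaque.

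By construction $w_*\leq w_\pm\leq w^*$ and $w_+(o)-w_-(o)=\delta$. Hence $w_+-w_-$ has a maximum at $o$. At that point $dw_+=dw_-$, so the two solutions have the same $X$ and $a^{ij}$. Subtracting their equations gives
\[
\eta\delta=a^{ij}\nabla_i\nabla_j(w_+-w_-)(o)\leq0 .
\]
Thus $\delta=0$, and $w$ is continuous. The bounds of Lemma \ref{lem:existence} and the Arzel\`a--Ascoli theorem now imply that all $x$-derivatives of $w$ are continuous as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stretch}]
Take $T=1/\eps$, and choose $\eta>0$ with $2\eta\sup_M|\alpha|_g\leq\eps$. Let $w$ be the leafwise smooth solution of \eqref{eq:bubble} obtained above. In the notation \eqref{eq:notation}, define
\[
g'=g+T^2\beta\otimes\beta,\qquad f'=f+\log W .
\]
These are leafwise smooth, $g'\geq g$, and
\[
|\beta|^2_{g'}=\frac{|\beta|_g^2}{1+T^2|\beta|_g^2}\leq\eps^2 .
\]
Apply \eqref{eq:graph} to a local primitive of $T\beta$, with $h=\eta w$. Discarding the squares and using \eqref{eq:Xw}, we find
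\[
P(g',f')\geq P(g,f)+2\eta X(w)\geq P(g,f)-2\eta|\alpha|_g\geq P(g,f)-\eps . \qedhere
\]
\end{proof}

\begin{remark}
The bounds on $w$ deteriorate as $\eta\to0$ or $T\to\infty$. This does no harm, because the loss of curvature $2\eta|\alpha|_g$ involves neither $T$ nor these bounds.
\end{remark}

\section{Constructing PSC metrics on foliated manifolds}\label{sec:construct}

We now combine the stretching of the leaves with an enlargement of the transverse directions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Q_j=N_j/N_{j-1}$, which we may assume has rank $q_j\geq1$. Choose a smooth metric $k_j$ in the given conformal class on $Q_j$. The forms $\alpha_j=\tau_{k_j}/q_j$ are leafwise closed. Corollary \ref{cor:stretch} provides smooth $g'>g$, $f'$ and $w_j$ such that
\begin{equation}\label{eq:step1}
P(g',f')>R_g-\frac\eps4,\qquad \sum_jq_j|\alpha_j+dw_j|^2_{g'}<\frac\eps4 .
\end{equation}
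Put $k_j'=e^{2w_j}k_j$. By \eqref{eq:conformal-B} its distortion is $\mathring B_j+(\alpha_j+dw_j)\otimes\mathrm{Id}$, and the two summands are orthogonal. Since $g'>g$, we obtain
\begin{equation}\label{eq:step2}
\sum_j|B_{k_j'}|^2_{g'}<\sum_j|\mathring B_j|^2_g+\frac\eps4 .
\end{equation}

Next choose a smooth splitting $N\cong Q_1\oplus\dots\oplus Q_m$ of the filtration. Since each $N_j$ is parallel, the Bott connection is the direct sum of the connections on the $Q_j$, plus $1$-forms $\Phi_{ij}$ with values in $\mathrm{Hom}(Q_j,Q_i)$ for $i<j$. For a constant $s\geq1$ let
\[
k=s^2k_1'\oplus s^4k_2'\oplus\dots\oplus s^{2m}k_m' .
\]
The distortion $B_k$ is $\bigoplus_jB_{k_j'}$ minus the $k$-symmetric part of $\sum\Phi_{ij}$. The norm of $\Phi_{ij}$ with respect to $k$ is $s^{i-j}$ times its norm for $s=1$. By \eqref{eq:step2} we can therefore fix $s$ so large that
\begin{equation}\label{eq:step3}
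|B_k|^2_{g'}<\sum_j|\mathring B_j|_g^2+\frac\eps2 .
\end{equation}

Finally, identify $N$ with the $G_0$-orthogonal complement of $T\cF$, and apply Proposition \ref{prop:adiabatic} to $(g',k,f')$. For large $\lambda$, the metric $G=g'\oplus\lambda^2k$ satisfies $G\geq G_0$ and
\[
R_G+2\Div_GZ-|Z|^2_G>P(g',f')-|B_k|^2_{g'}-\frac\eps4 .
\]
Together with \eqref{eq:step1} and \eqref{eq:step3}, this proves \eqref{eq:main}.

If $R_g>\sum_j|\mathring B_j|_g^2$, then by compactness the right side of \eqref{eq:main} is positive for small $\eps$. Lemma \ref{lem:conformal} then gives a PSC metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim1}]
Leaves of positive scalar curvature have dimension at least two, so $\dim M\geq3$. Extend the PSC metric $g$ on $T\cF$ to a metric $G_0$ on $M$. The bundle $N$ has rank one, so its shear vanishes. Apply Theorem \ref{thm:main} with $m=1$.
\end{proof}

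\section{Foliations in dimension four and in codimension two}\label{sec:low}

\begin{proof}[Proof of Theorem \ref{thm:dim4}]
The leaves have dimension $p\geq2$. The case $q=0$ is trivial, and the case $q=1$ is Theorem \ref{thm:codim1}. Only $p=q=2$ remains, and this case is classical.

The leaves are complete surfaces whose Gauss curvature has a positive lower bound. By the Bonnet--Myers theorem they are compact with finite fundamental group. By the local Reeb stability theorem \cite[Chapter 2]{MM}, each leaf $L$ has a saturated neighborhood of the form $(\tilde L\times D^2)/\pi_1(L)$, where the finite group $\pi_1(L)$ acts orthogonally on $D^2$.

The Euclidean metric of $D^2$ gives a parallel metric on $N$ over this neighborhood. Multiply it by a radial cutoff function on $D^2$, which is constant on leaves. Summing over a finite cover of $M$ produces a parallel metric on all of $N$. Its shear is zero, so Theorem \ref{thm:main} applies.
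\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:SW}]
The Seiberg--Witten invariants of a closed oriented PSC $4$-manifold with $b^+\geq2$ vanish \cite{Witten}. So the first assertion follows from Theorem \ref{thm:dim4}.

Let $Y=K3\#2\overline{\CP}{}^2$ and $M=Y\#13(S^1\times S^3)$. The manifold $Y$ is symplectic with $b^+=3$. It has a non-zero Seiberg--Witten invariant \cite{Taubes}, and hence no PSC metric. It is obtained from $M$ by surgeries on circles, which have codimension three and thus preserve the existence of PSC metrics \cite{GL80,SY79}. So $M$ has no PSC metric, and by Theorem \ref{thm:dim4} it has no PSC foliation.

On the other hand $\chi(M)=26-2\cdot13=0$, so $M$ has a smooth foliation of codimension one by Thurston's theorem \cite{Thurston}. By Freedman's classification \cite{Freedman}, $Y$ is homeomorphic to $3\CP^2\#21\overline{\CP}{}^2$. Thus $M$ is homeomorphic to a connected sum of PSC manifolds, which is PSC by \cite{GL80,SY79}.
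\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim2}]
Let $\pi\colon E\to M$ be the bundle of rays in $N$. Foliated charts of $M$ give charts $(x,y,[\xi])$ of $E$, where $[\xi]$ is a ray in $\R^2$. The transition maps have the form
\[
(x,y,[\xi])\longmapsto\big(x'(x,y),\ y'(y),\ [Dy'(y)\xi]\big).
\]
Hence the sets where $(y,[\xi])$ is constant are the plaques of a foliation $\hat\cF$ of $E$, of codimension three. Its leaves cover the leaves of $\cF$, so it is a PSC foliation.

In the normal bundle of $\hat\cF$, let $N_1$ be the line tangent to the fibers of $\pi$. Let $N_2$ be the plane of vectors whose $y$-component is a multiple of $\xi$. Both are preserved by the transition maps and are independent of $x$ in each chart, so they are parallel. All the quotients of this filtration have rank one, and Theorem \ref{thm:main} gives a PSC metric on $E$.

Suppose now that $N$ is trivial and that $M$ is connected and orientable, of dimension five or six. Then $E\cong M\times S^1$, so $M\times\R$ has a complete metric of uniformly positive scalar curvature. Since $\dim(M\times\R)\leq7$, the $\mu$-bubble construction in a sufficiently long band gives a closed embedded PSC hypersurface separating the two ends \cite[\S3]{CMM}. R\"ade \cite[Proposition 2.17]{Rade} proved that a closed connected oriented manifold $M$ of dimension at least five admits a PSC metric whenever $M\times\R$ contains such a hypersurface.
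\end{proof}

\appendix

\section{The adiabatic limit}\label{app:adiabatic}

\begin{proof}[Proof of Proposition \ref{prop:adiabatic}]
Let $\mathcal H\cong N$ be the chosen complement. In a foliated chart, take a $g$-orthonormal frame $e_i$ of $T\cF$ and a $k$-orthonormal frame $Y_a$ of $\mathcal H$. The fields $e_i$ and $e_a=\lambda^{-1}Y_a$ form a $G_\lambda$-orthonormal frame. Its structure functions depend on $\lambda$ as follows.
\begin{itemize}
\item The bracket $[e_i,e_j]$ is tangent to $\cF$ and independent of $\lambda$.
\item The $e_b$-components of $[e_i,e_a]$ are independent of $\lambda$. They are the coefficients of the Bott connection in the frame $Y_a$.
\item The $e_j$-components of $[e_i,e_a]$, and all components of $[e_a,e_b]$, are fixed smooth functions multiplied by $\lambda^{-1}$ or $\lambda^{-2}$.
\end{itemize}

By the Koszul formula, scalar curvature is a universal linear combination of first derivatives of structure functions along the frame and of products of two structure functions. A derivative along $e_a$ carries a factor $\lambda^{-1}$. So, up to a uniform error $O(\lambda^{-1})$, we may compute $R_{G_\lambda}$ using only the first two kinds of structure functions and their leafwise derivatives.

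On the plaque $\{y=y_0\}$, these are exactly the structure functions of the model metric
\[
g_{ij}(x,y_0)\,dx^idx^j+k_{ab}(x,y_0)\,dy^ady^b
\]
in the corresponding $y$-independent frame. Write $B=B_k$ and $\tau=\tau_k$. In the model the plaques are totally geodesic, and the transversals are flat with second fundamental form $B$, up to sign. The Riccati and Gauss equations give the following sums of sectional curvatures:
\[
\sum_{i,a}\mathrm{sec}(e_i,e_a)=-\Div\tau-|B|^2,\qquad \sum_{a\neq b}\mathrm{sec}(e_a,e_b)=|B|^2-|\tau|^2 .
\]
The first sum enters the scalar curvature twice. Consequently
\[
R_{G_\lambda}=R_g-2\Div\tau-|\tau|^2-|B|^2+O(\lambda^{-1}).
\]

In a foliated chart the volume density of $G_\lambda$ is $\lambda^q\sqrt{\det g}\sqrt{\det k}$. Hence $\Div_{G_\lambda}Z=\Div Z+\tau(Z)$ for every leafwise vector field $Z$. For $Z=(df+\tau)^\sharp$ this gives
\begin{align*}
2\Div_{G_\lambda}Z-|Z|^2_{G_\lambda}&=2\Delta f+2\Div\tau+2\langle\tau,df+\tau\rangle-|df+\tau|^2\\
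&=2\Delta f-|\nabla f|^2+2\Div\tau+|\tau|^2 .
\end{align*}
Adding this to the formula for $R_{G_\lambda}$ proves the proposition.
\end{proof}

\end{document}
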